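\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\U}{{\rm U}}
\newcommand{\Cas}{{\rm Cas}}
\newcommand{\coind}{{\rm coind}}
\newcommand{\nul}{{\rm null}}
\newcommand{\db}{\bar\partial}
\newcommand{\ip}{\,\lrcorner\,}
\newcommand{\E}{\mathscr E}
\newcommand{\T}{\mathscr T}
\newcommand{\Oo}{\mathscr O}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title[The coindex of Sasaki Einstein manifolds]{The coindex of Sasaki Einstein manifolds and \\ stable Einstein metrics with Killing spinors}
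\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the coindex of a compact Sasaki Einstein manifold from below in terms of the small eigenvalues on $2$-forms and the deformations of negative weight of its cone. In dimension five the bound is an equality. We also give a formula for the coindex of any $3$-Sasakian manifold. It turns out that real Killing spinors do not force instability: every odd dimension $\geq 5$ contains a linearly stable example of non-constant curvature, which is simply connected unless the dimension is $7$, $9$ or $17$. In particular, $S^5$ carries non-round Einstein metrics which are strictly stable and dynamically stable for the Ricci flow.
\end{abstract}

\maketitle

\section{\bf Introduction}

In this article we count the destabilizing directions of Sasaki Einstein metrics. Let $(M,g)$ be a compact connected Einstein manifold with Einstein constant $E>0$. On trace-free and divergence-free symmetric $2$-tensors (TT-tensors), the second variation of the Einstein-Hilbert action is a negative multiple of the quadratic form of
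$$
\Delta_E \;=\; \Delta_L-2E \;=\; \nabla^*\nabla-2\mathring R ,
$$
where $\Delta_L$ is the Lichnerowicz Laplacian. The {\em coindex} $\coind(g)$ is the number of negative eigenvalues of $\Delta_E$ on TT-tensors, and the {\em nullity} $\nul(g)$ is the dimension of its kernel there. The metric is {\em linearly stable} if $\coind(g)=0$, and {\em strictly stable} if also $\nul(g)=0$. We refer to \cite{SS25} for a survey.

Compact manifolds with a parallel spinor are linearly stable \cite{DWW05}. For real Killing spinors the evidence has pointed the other way. Many unstable families were found in \cite{Wa17} and \cite{WW18}, and it is noted in \cite{WW18} that the round spheres were the only known stable examples. Semmelmann, Wang and Wang \cite{SWW22} then proved that $\coind(g)\geq b_2$ for Sasaki Einstein manifolds of dimension at least $5$, that $\coind(g)\geq b_3$ for nearly parallel ${\rm G}_2$ manifolds, and that $\coind(g)\geq b_2+b_3$ when both structures are present. They also showed that the Berger space is unstable, although it is a rational homology sphere. This leaves two questions. What is the coindex? And is every Sasaki Einstein metric of non-constant curvature unstable, whatever its Betti numbers?

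Recall that $(M^{2n+1},g)$ is Sasaki Einstein if the cone $C=(0,\infty)\times M$, with the metric $dr^2+r^2g$, is Ricci-flat and K\"ahler. Then $E=2n$, and $\xi=J(r\partial_r)$ is the Reeb field. A tensor has {\em weight} $k$ if $L_\xi$ acts on it by $ik$. Let $\Theta$ be the holomorphic tangent bundle of $C$. We use two invariants:
\begin{enumerate}
\item[(a)] $t_k$, the complex dimension of the weight $k$ part of $H^1(C,\Theta)$;
\item[(b)] $N$, the number of eigenvalues in $[0,4n-4)$ of the Hodge Laplacian on $2$-forms of $M$, counted with multiplicity.
\end{enumerate}
Clearly $N\geq b_2$. The space $H^1(C,\Theta)$ is the space $T^1$ of first order deformations of the cone singularity \cite{Sc71}, so the $t_k$ can be computed without knowing the metric. Our first result is:

\begin{thm}\label{bound}
Let $(M^{2n+1},g)$ be a compact Sasaki Einstein manifold with $n\geq2$. Then
$$
\coind(g)\;\geq\; N\;+\;2\sum_{-2n<k<0}t_k .
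$$
If $n=2$, equality holds.
\end{thm}

This contains both Sasaki Einstein bounds of \cite{SWW22}: the term $b_3$ in dimension $7$ comes from the single weight $k=-4$ (Remark \ref{b3}). In dimension five $N$ can be eliminated, and the stability problem becomes algebraic.

\begin{thm}\label{five}
Let $(M^5,g)$ be a compact simply connected Sasaki Einstein manifold. Then
\begin{align*}
\coind(g)&\;=\;3\,b_2\;+\;6\sum_{-3<k<-2}t_k\;+\;4\sum_{-2\leq k<-1}t_k\;+\;2\sum_{-1\leq k<0}t_k ,\\
\nul(g)&\;=\;2\,(t_{-2}+t_{-1}+t_0).
\end{align*}
In particular, $g$ is linearly stable if and only if $b_2=0$ and $t_k=0$ for $-3<k<0$.
\end{thm}

Applied to two of the metrics of Boyer, Galicki and Koll\'ar \cite{BGK05}, this answers the second question in the negative, even on the sphere.

\begin{thm}\label{sphere}
The Sasaki Einstein metrics on the links of
$$
z_0^2+z_1^3+z_2^7+z_3^{41}=0\qquad\mbox{and}\qquad z_0^2+z_1^3+z_2^{11}+z_3^{13}=0
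$$
are two non-homothetic, non-round Einstein metrics on $S^5$. Both are strictly stable, and both are dynamically stable for the Ricci flow.
\end{thm}

We turn next to $3$-Sasakian manifolds. Their three Reeb fields generate an action of $\Sp(1)$, and we say that $M$ is {\em of type} $\SO(3)$ if $-1\in\Sp(1)$ acts trivially. All homogeneous examples other than the spheres are of this type.

\begin{thm}\label{three}
Let $(M^{2n+1},g)$ be a compact $3$-Sasakian manifold with $n\geq 3$, and let $N_1$ be the multiplicity of the eigenvalue $2n-3$ of the Hodge Laplacian on $2$-forms. Then
$$
\coind(g)\;=\;3\,(b_2+N_1).
$$
If $M$ is of type $\SO(3)$, then $N_1=0$, so $g$ is linearly stable if and only if $b_2=0$.
\end{thm}

One consequence is that $b_2$, unlike $b_3$, need not destabilize a nearly parallel ${\rm G}_2$ metric.

\begin{cor}\label{G2}
There are infinitely many homotopy types of linearly stable nearly parallel ${\rm G}_2$ manifolds with fundamental group $\Z_2$. There is also a linearly stable nearly parallel ${\rm G}_2$ manifold with $b_2=1$ and fundamental group $\Z_2\times\Z_2$.
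\end{cor}

Adding a computation on circle bundles over Hermitian symmetric spaces, we obtain counterexamples in all dimensions.

\begin{thm}\label{all}
In every odd dimension $\geq5$ there is a compact, linearly stable Sasaki Einstein manifold which has non-constant curvature and admits real Killing spinors. In dimensions other than $7$, $9$ and $17$ it can be chosen simply connected.
\end{thm}

We do not know whether simply connected examples exist in these three dimensions, and we have no exact formula for the coindex of a general Sasaki Einstein manifold of dimension $\geq7$.

The proofs take place on the cone. The passage from $\Delta_E$ to harmonic tensors on $C$ is standard, see \cite{GHP03}, and our treatment of harmonic $1$-forms of slow growth is close to that of Hein and Sun \cite{HS17}. Van Coevering \cite{vC17} related deformations of the transverse complex structure to infinitesimal Einstein deformations, which corresponds to the weight $k=0$ here. In the physics literature, Kohn-Rossi cohomology and Jacobian rings are known to produce special Kaluza-Klein modes on Sasaki Einstein manifolds \cite{EST14}, \cite{KT18}. The point of Theorem \ref{five} is that in dimension five they account for all non-positive modes of $\Delta_E$. Theorem \ref{three} rests on a spectral gap for $2$-forms. For forms on a smooth quaternion-K\"ahler base this gap is due to Homma and Semmelmann \cite[Theorem B]{HoS26}. Our proof is different, and is modelled on the unitarity bounds for the superconformal algebra of a hyperk\"ahler cone, cf.\ \cite{Si16}.

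\section{\bf Harmonic tensors on the cone}\label{cone}

Throughout, $(M^{2n+1},g)$ is a compact connected Sasaki Einstein manifold with $n\geq2$ and contact form $\eta$. We identify $M$ with $\{r=1\}\subset C$. Tensors are complex valued, and $(s,t)$ and $\|s\|$ denote the Hermitian $L^2$-product and norm of their values along $M$.

Put $X=r\partial_r$ and $Z=\frac12(X-i\xi)$. On $C$ we have $\nabla X={\rm id}$ and $\nabla\xi=J$, and the curvature tensor is annihilated by $X$ and $\xi$. A tensor is {\em horizontal} if it vanishes whenever one argument is $X$ or $\xi$. We say that $s$ has {\em rate} $\lambda$ if $\nabla_Xs=\lambda s$, and {\em charge} $c$ if $\nabla_\xi s=ics$. A covariant tensor of type $(p,q)$ and weight $k$ has charge $k-p+q$. Differentiation preserves the weight and lowers the rate by one.

Let $\Delta$ be the Lichnerowicz Laplacian of $C$; a tensor in its kernel is {\em harmonic}. As $C$ is Ricci-flat and K\"ahler, $\Delta$ commutes with parallel bundle maps, with $\partial$, $\db$ and their adjoints, and with the divergence $\delta$ of $2$-tensors. On ordinary and on $\Theta$-valued forms it equals $2(\db\db^*+\db^*\db)$. On $\Lambda^{p,0}$ and $\Lambda^{0,p}$ it equals
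$$
\nabla^*\nabla\;=\;2(\nabla^{0,1})^*\nabla^{0,1}\;=\;2(\nabla^{1,0})^*\nabla^{1,0}.
$$
The Leibniz rule gives, for $s$ of rate $\lambda$ and for a $1$-tensor or $2$-tensor $t$,
\begin{align}
\Delta(r^as)&=r^a\Delta s-a(a+2\lambda+2n)\,r^{a-2}s, \label{power}\\
\Delta(X\ip t)&=X\ip\Delta t+2\,\delta t. \label{contract}
\end{align}
By (\ref{power}), the rate of a harmonic tensor can be changed from $\lambda$ to $-2n-\lambda$ without losing harmonicity.

If $h$ is a trace-free symmetric $2$-tensor or a $2$-form on $M$, then $r^{\lambda+2}h$ has rate $\lambda$, and it is divergence-free exactly when $h$ is. For a TT-tensor $h$ and a coclosed $2$-form $\alpha$ one has the well-known formulas
\begin{align}
\Delta(r^{\lambda+2}h)&=r^\lambda\big(\Delta_E-\lambda(\lambda+2n)\big)h, \label{TT}\\
\Delta(r^{\lambda+2}\alpha)&=r^\lambda\big(\Delta_M-(4n-4)-\lambda(\lambda+2n)\big)\alpha, \label{forms}
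\end{align}
where $\Delta_M$ is the Hodge Laplacian of $M$. We also recall that $\Delta_E\geq-n^2$ on TT-tensors \cite{GHP03}, \cite{Wa17}. Indeed, $\Delta$ is non-negative on compactly supported $2$-tensors, being a Dolbeault Laplacian on each type or its conjugate, and $n^2$ is the sharp Hardy constant of $C$. Hence a TT-eigentensor $h$ with eigenvalue $\nu\leq0$ has a {\em harmonic extension} $r^{\lambda+2}h$ with
$$
\nu=\lambda(\lambda+2n),\qquad -n\leq\lambda\leq0 .
$$

Our main tool is a Green formula. Let $D=\sigma\circ\nabla$ with $\sigma$ parallel, and let $s$ and $t$ have rates $\lambda$ and $\lambda'$. Then $\langle Ds,t\rangle-\langle s,D^*t\rangle$ is the divergence of a vector field of rate $\lambda+\lambda'$. Integration over $M$ gives
\begin{equation}\label{green}
(Ds,t)-(s,D^*t)\;=\;(\lambda+\lambda'+2n+1)\,\big(s,\sigma(dr)^*t\big).
\end{equation}
Along $M$, the operator $\sigma(dr)^*$ is contraction with $X$ for $D=\nabla$, with $Z$ for $D=\nabla^{1,0}$, and with $\bar Z$ for $D=\nabla^{0,1}$ or $D=\db$.

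\begin{lemma}\label{vanish}
Let $s\neq0$ be a harmonic section of $\Lambda^{p,0}$ or $\Lambda^{0,p}$, $p\geq0$, of rate $\lambda>-2n$ and charge $c$. Then $\lambda\geq|c|$. Moreover, $\nabla^{0,1}s=0$ if and only if $\lambda=c$, and $\nabla^{1,0}s=0$ if and only if $\lambda=-c$.
\end{lemma}

\begin{proof}
Since $\nabla_{\bar Z}s=\frac12(\lambda-c)s$ and $\nabla_Zs=\frac12(\lambda+c)s$, formula (\ref{green}) with $t=Ds$ gives
$$
\|\nabla^{0,1}s\|^2=(\lambda+n)(\lambda-c)\|s\|^2,\qquad \|\nabla^{1,0}s\|^2=(\lambda+n)(\lambda+c)\|s\|^2 .
$$
The sum is $\|\nabla s\|^2\geq\lambda^2\|s\|^2$, so $\lambda(\lambda+2n)\geq0$. Hence $\lambda\geq0$, and all claims follow from the two identities.
\end{proof}

The harmonic sections of a given rate form a finite dimensional space, which splits according to the charge. So in these bundles a harmonic section of rate in $(-2n,0)$ vanishes, and one of rate $0$ is parallel.

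Let $\E_\nu$ be the complexified $\nu$-eigenspace of $\Delta_E$ on TT-tensors, and let $\E^{p,q}_\nu$ be the subspace of horizontal tensors of type $(p,q)$.

\begin{prop}\label{types}
If $\nu\leq0$, then $\E_\nu=\E^{2,0}_\nu\oplus\E^{1,1}_\nu\oplus\E^{0,2}_\nu$.
\end{prop}

\begin{proof}
Take an element of $\E_\nu$ of weight $k$, and write its harmonic extension as $h=h^{2,0}+h^{1,1}+h^{0,2}$. Each summand is harmonic and trace-free. Its divergence is a harmonic $1$-form of rate $\lambda-1\in(-2n,0)$, and so vanishes. By (\ref{TT}) it remains to show that each summand is annihilated by $X$, since it is then horizontal by its type. As $X\ip h=0$, the $(1,0)$-form $P=X\ip h^{2,0}$ is minus the $(1,0)$-part of $X\ip h^{1,1}$. We show that $P=0$; the $(0,1)$-parts are then handled by conjugation.

Suppose $P\neq0$. By (\ref{contract}), $P$ is harmonic. It has rate $\lambda+1$ and charge $k-1$. Formula (\ref{green}) gives
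$$
(\nabla^{1,0}P,h^{2,0})\;=\;2(\lambda+n+1)\|P\|^2\;=\;-(\nabla^{0,1}P,h^{1,1}).
$$
So $\nabla^{1,0}P$ and $\nabla^{0,1}P$ are both nonzero, and Lemma \ref{vanish} yields $|k-1|<\lambda+1\leq1$. Thus $0<k<2$. The harmonic forms $\partial P$ and $\delta P$ have rate $\lambda\leq0$ and nonzero charges $k-2$ and $k$, so they vanish. Therefore $f=X\ip P=Z\ip P$ is harmonic by (\ref{contract}), and Cartan's formula gives
$$
\partial f\;=\;L_ZP\;=\;\tfrac12(\lambda+2+k)\,P .
$$
The factor is positive because $k>-\lambda$. The harmonic form $\db f$ has rate $\lambda+1$ and charge $k+1>\lambda+1$, so it vanishes too. Hence $P$ is holomorphic, contradicting $\nabla^{0,1}P\neq0$.
\end{proof}

\section{\bf A lower bound for the coindex}

We treat the Hermitian and the anti-Hermitian tensors in turn. For harmonic forms, the next lemma is the construction of \cite{SWW22}.

\begin{lemma}\label{hermitian}
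For $\nu\leq0$, the map $\alpha\mapsto\alpha(\cdot,J\cdot)$ identifies $\E^{1,1}_\nu$ with the space of coclosed, horizontal, primitive $(1,1)$-forms on $M$ satisfying $\Delta_M\alpha=(\nu+4n-4)\alpha$. If $\nu<0$, every $2$-form with this eigenvalue is of this kind.
\end{lemma}

\begin{proof}
Since $J$ is parallel on $C$, the first claim follows by comparing (\ref{TT}) and (\ref{forms}). Now let $\Delta_M\alpha=\kappa\alpha$ with $0\leq\kappa<4n-4$. On coclosed $1$-forms we have $\Delta_M\geq2E=4n$, so $\delta\alpha=0$. By (\ref{forms}), $r^{\lambda+2}\alpha$ is harmonic for some $\lambda\in[-2,0)$. By Lemma \ref{vanish} its components of type $(2,0)$ and $(0,2)$ and its trace vanish. Being of type $(1,1)$ and annihilated by $X$, it is horizontal.
\end{proof}

By averaging over the closure of the Reeb flow, $t_k$ is the dimension of the first cohomology of the weight $k$ part of the Dolbeault complex of $\Theta$. Let $\T_k$ be the space of $\Theta$-valued $(0,1)$-forms $\mu$ on $C$ of weight $k$ and rate $k$ such that
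$$
\bar Z\ip\mu=0,\qquad \db\mu=0,\qquad \db^*\mu=0 .
$$

\begin{lemma}\label{hodge}
We have $\dim\T_k=t_k$.
\end{lemma}

\begin{proof}
On $\Theta$-valued forms of weight $k$ we have
\begin{equation}\label{cartan}
\db(\bar Z\ip\mu)+\bar Z\ip\db\mu\;=\;L_{\bar Z}\mu\;=\;\tfrac12(L_X-k)\mu .
\end{equation}
Let $K^\bullet$ be the subcomplex of forms of weight $k$ with $\bar Z\ip\mu=0$ and $L_{\bar Z}\mu=0$. Given a closed $(0,1)$-form $\mu$ of weight $k$, we solve the ordinary differential equation $L_{\bar Z}v=\bar Z\ip\mu$ along the rays of $C$, with $v$ of weight $k$. Then $\mu-\db v\in K^1$. If $\db v\in K^1$, then $v\in K^0$. Hence $t_k=\dim H^1(K^\bullet)$.

Restriction to $M$ identifies $K^\bullet$ with the weight $k$ part of the tangential Cauchy-Riemann complex of $\Theta|_M$. The Laplacian $\Box_b$ of that complex commutes with $L_\xi$, and $\Box_b-L_\xi^2$ is elliptic. So Hodge theory applies in each weight, and every class contains exactly one element orthogonal to $\db K^0$. By (\ref{green}), an element $\mu\in K^1$ is orthogonal to $\db K^0$ if and only if $\db^*\mu=0$.
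\end{proof}

We use the metric to identify $\Theta$ with $\Lambda^{0,1}$. A $\Theta$-valued $(0,1)$-form of weight $k$ then becomes a covariant tensor of type $(0,2)$ and charge $k+2$, and $\db^*$ becomes the divergence.

\begin{lemma}\label{anti}
Let $-2n\leq k\leq0$. Then every $\mu\in\T_k$ is symmetric and horizontal, and restriction to $M$ embeds $\T_k$ into $\E^{0,2}_{k(k+2n)}$.
\end{lemma}

\begin{proof}
The tensor $\mu$ is harmonic. So is $r^{\lambda-k}\mu$, where $\lambda=\max(k,-2n-k)\in[-n,0]$. Its skew part is a harmonic $(0,2)$-form of rate $\lambda$ and charge $k+2$. By Lemma \ref{vanish} it can only be nonzero if $\lambda=0$ and $k=-2$, which is impossible as $n\geq2$. Thus $\mu$ is symmetric, and it is horizontal because $\bar Z\ip\mu=0$. It is trace-free by its type, and divergence-free. The eigenvalue is given by (\ref{TT}).
\end{proof}

Conjugation exchanges $\E^{0,2}_\nu$ and $\E^{2,0}_\nu$, and different weights are linearly independent. Hence the three lemmas prove the inequality in Theorem \ref{bound}.

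\begin{rmk}\label{b3}
Suppose that $C$ has a parallel holomorphic volume form $\Omega$, for instance that $M$ is simply connected. The form $\Omega$ has weight $n+1$. Harmonic $n$-forms on $M$ are basic and primitive, and their components of each type are harmonic \cite[Ch.~7]{BG08}. If $\beta$ is such a form of type $(n-1,1)$, then $\partial\log r^2\wedge\beta$ is closed and primitive of middle degree, hence coclosed. Writing it as $\mu\ip\Omega$ gives an element $\mu\in\T_{-n-1}$. For $n=3$, harmonic $3$-forms have only components of type $(2,1)$ and $(1,2)$, so $2t_{-4}\geq b_3$.
\end{rmk}

\section{\bf Sasaki Einstein manifolds of dimension five}

In this section $n=2$. We first show that Lemma \ref{anti} produces all anti-Hermitian eigentensors with $\nu\leq0$.

\begin{lemma}\label{onto}
For $\nu\leq0$, the space $\E^{0,2}_\nu$ is the sum of the $\T_k$ with $k(k+4)=\nu$.
\end{lemma}

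\begin{proof}
If $g$ has constant curvature, then $\Delta_E=\nabla^*\nabla+2$ on TT-tensors and there is nothing to prove. Assume that it does not. Let $\phi\neq0$ be the harmonic extension of an element of $\E^{0,2}_\nu$ of weight $k$. We view it as a $\Theta$-valued $(0,1)$-form of rate $\lambda\in[-2,0]$, and put
$$
W\;=\;\db r^2\wedge\db\phi\;=\;\db(r^2\,\db\phi).
$$
By (\ref{power}), $\Delta(r^2\db\phi)$ is a constant multiple of $\db\phi$. So $W$ is a harmonic section of $\Lambda^{0,3}\otimes\Theta$ of rate $\lambda$.

The universal cover of $M$ is compact, and on its cone $\Lambda^{0,3}$ has a parallel section. There $W$ becomes a harmonic $(0,1)$-form of rate $\lambda\in[-2,0]$, which is zero or parallel by Lemma \ref{vanish}. A nonzero parallel $1$-form, evaluated on $X$, would give a nonconstant function with $\nabla df=-fg$ on the link. Obata's theorem excludes this. Hence $W=0$.

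Contracting with $\bar Z$ and using (\ref{cartan}), we obtain
$$
r^2\,\db\phi\;=\;\tfrac12(\lambda-k)\,\db r^2\wedge\phi .
$$
This says that $\mu=r^{k-\lambda}\phi$ is $\db$-closed. It is also $\db^*$-closed, because $\db^*\phi=0$ and $\bar Z\ip\phi=0$. Thus $\mu\in\T_k$, and (\ref{TT}) gives $\nu=k(k+4)$.
\end{proof}

Together with Proposition \ref{types} and Lemmas \ref{hermitian}, \ref{hodge} and \ref{anti}, this shows that equality holds in Theorem \ref{bound} for $n=2$. That theorem is now proved.

Let $U_j$ be the space of horizontal primitive $(1,1)$-forms $\alpha$ on $M$ of weight $j$ with $\eta\wedge d\alpha=0$, and put $u_j=\dim U_j$. Conjugation shows that $u_{-j}=u_j$.

\begin{lemma}\label{U}
For $\nu\leq0$, the space $\E^{1,1}_\nu$ is isomorphic to the sum of the $U_j$ with $j^2-4=\nu$, and $u_0=b_2$. If $M$ is simply connected, then $u_j=t_{j-3}$ for $-1\leq j\leq3$.
\end{lemma}

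\begin{proof}
A horizontal primitive $(1,1)$-form $\alpha$ is anti-self-dual on $\ker\eta$. So $d\eta\wedge\alpha=0$ and, for the appropriate orientation, $*\alpha=-\eta\wedge\alpha$. It follows that $\alpha$ is coclosed if and only if $\eta\wedge d\alpha=0$. If $\alpha$ has weight $j$, this means $d\alpha=ij\,\eta\wedge\alpha$. Then $*d\alpha=-ij\alpha$ and $\Delta_M\alpha=j^2\alpha$. The first two claims now follow from Lemma \ref{hermitian}.

Let $M$ be simply connected, and let $\Omega$ be the parallel volume form. The parallel isomorphism $\mu\mapsto\chi=\mu\ip\Omega$ takes $\Theta$-valued $(0,1)$-forms to $(2,1)$-forms, and commutes with $\db$ and $\db^*$. It takes the symmetric horizontal $\mu$ of rate and weight $j-3$ exactly onto the forms
$$
\chi\;=\;\partial\log r^2\wedge r^j\alpha ,
$$
where $\alpha$ is a horizontal primitive $(1,1)$-form of weight $j$ on $M$. Such a $\chi$ is primitive of middle degree, so $*\chi$ is a multiple of $\chi$. Therefore $\db^*\chi=0$ if and only if $\partial\chi=0$, and $\mu\in\T_{j-3}$ if and only if $d\chi=0$. Using $\partial\log r^2=dr/r+i\eta$ and $d\eta\wedge\alpha=0$, we find
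$$
d\chi\;=\;-r^j\,\partial\log r^2\wedge(d\alpha-ij\,\eta\wedge\alpha).
$$
The last factor is horizontal, so $d\chi=0$ if and only if $\alpha\in U_j$. For $-1\leq j\leq3$, all elements of $\T_{j-3}$ are symmetric and horizontal by Lemma \ref{anti}. Hence $U_j\cong\T_{j-3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
By Proposition \ref{types} and the two preceding lemmas,
$$
\coind(g)=\sum_{-2<j<2}u_j+2\sum_{-1<j<3}u_j,\qquad \nul(g)=u_{-2}+u_2+2(u_{-1}+u_3).
$$
Now substitute $u_0=b_2$ and $u_{\pm j}=t_{j-3}$ for $0<j\leq3$.
\end{proof}

\begin{cor}\label{index}
Let $M^5$ be compact, simply connected and Sasaki Einstein. If the Reeb flow has period $2\pi/3$, then $\coind(g)=3b_2$ and $\nul(g)=2t_0$.
\end{cor}

\begin{proof}
All weights are multiples of $3$.
\end{proof}

\begin{rmk}
For an isolated toric Gorenstein threefold singularity, $T^1$ is concentrated in the weight opposite to that of $\Omega$ \cite{Al97}. So a simply connected toric Sasaki Einstein $5$-manifold has coindex exactly $3b_2$ and nullity zero.
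\end{rmk}

\section{\bf Stable Einstein metrics on the five-sphere}

Suppose that $C=Y\setminus\{0\}$, where $Y=\{f=0\}\subset\C^4$ has an isolated singularity and the coordinates and $f$ are eigenfunctions of $\xi$. Since $Y$ is Stein of depth $3$, we have $H^1(C,\Oo)=0$ and $H^0(C,\Oo)=\Oo(Y)$. The exact sequence $0\to\Theta\to\Oo^4\to\Oo\to0$, in which the last map is $df$, therefore gives
$$
H^1(C,\Theta)\;\cong\;\C[z_0,\dots,z_3]\big/(\partial_0f,\dots,\partial_3f).
$$
Here the class of a monomial $p$ has weight ${\rm wt}(p)-{\rm wt}(f)$. The residue volume form of $Y$ differs from $\Omega$ by a nowhere vanishing homogeneous holomorphic function, which must be constant. So
\begin{equation}\label{normal}
\textstyle\sum_i{\rm wt}(z_i)-{\rm wt}(f)\;=\;3 .
\end{equation}

We use the following result of \cite{BGK05}. Let $a_0,\dots,a_3\geq2$ be pairwise coprime, with $1<\sum1/a_i<1+\frac32\min(1/a_i)$. Then the link of $f=\sum z_i^{a_i}$ is diffeomorphic to $S^5$ and carries a Sasaki Einstein metric with cone $Y\setminus\{0\}$. Its Reeb field is a positive multiple of the generator of the circle action with weights $w_i=d/a_i$, where $d=\prod a_i$.

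\begin{proof}[Proof of Theorem \ref{sphere}]
For the exponents $(2,3,7,41)$ and $(2,3,11,13)$ we have
$$
w=(861,574,246,42),\quad d=1722,\qquad\mbox{and}\qquad w=(429,286,78,66),\quad d=858 .
$$
In both cases $\sum w_i=d+1$, that is, $\sum 1/a_i=1+1/d$. So the existence result applies. By (\ref{normal}), $z_i$ has weight $3w_i$, and the Reeb flow has period $2\pi/3$. Corollary \ref{index} gives $\coind(g)=3b_2(S^5)=0$.

The Jacobian ring is spanned by the monomials $\prod z_i^{e_i}$ with $0\leq e_i\leq a_i-2$. Such a monomial contributes to $t_0$ only if $\sum e_i/a_i=1$. This would force $a_i\mid e_i$, and hence $e_i=0$, for all $i$. So $t_0=0$ and $g$ is strictly stable.

The volume of the link is $\pi^3d\,(\sum w_i-d)^3/(27\prod w_i)=\pi^3/(27d^2)$, see \cite{GMSY07}. The two metrics and the round metric of volume $\pi^3$ have the same Einstein constant, so no two of them are homothetic.

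By a theorem of Kr\"oncke \cite{Kr20} (see also \cite[Section 2]{SS25}), a strictly stable Einstein metric is dynamically stable if the first positive eigenvalue on functions exceeds $2E=8$. Consider an eigenfunction of weight $k\in3\Z$ with eigenvalue $\lambda(\lambda+4)$, where $\lambda>0$. It extends to a harmonic function $F$ on $C$ of rate $\lambda$. If $k\neq0$, then $\lambda\geq3$ by Lemma \ref{vanish}. If $k=0$, the same lemma shows that $\db F\neq0$. This form has rate $\lambda-1$ and charge $1$, so $\lambda\geq2$. In either case the eigenvalue is at least $12$.
\end{proof}

\begin{rmk}
The coindex of Sasaki Einstein metrics on $S^5$ is unbounded. By \cite{CS19}, for $p\geq2$ the link of $z_0z_1+z_2^p+z_3^{p+1}$ is a five-sphere carrying such a metric. By (\ref{normal}), the monomial $z_2^{i}z_3^{p-1-i}$, $0\leq i\leq p-2$, gives a nonzero class of weight $3(i-2p)/(2p+1)\in(-3,-1)$. So the coindex is at least $4(p-1)$.
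\end{rmk}

\section{\bf $3$-Sasakian and nearly parallel ${\rm G}_2$ manifolds}

Let $M$ be $3$-Sasakian with $n\geq3$. The cone is hyperk\"ahler, with complex structures $J_1=J,J_2,J_3$ and Reeb fields $\xi_a=J_aX$. The flow of $\xi=\xi_1$ is $2\pi$-periodic, and at time $\pi$ it is the action of $-1\in\Sp(1)$. So all weights are integers, and they are even if $M$ is of type $\SO(3)$.

\begin{lemma}\label{triple}
For $\nu<0$, the space $\E_\nu$ is the direct sum of the three spaces $\E^{1,1}_\nu$ defined by $J_1,J_2,J_3$. Hence $\coind(g)=3N$.
\end{lemma}

\begin{proof}
Write the harmonic extension of an element of $\E_\nu$ as $h_0+h_1+h_2+h_3$. Here $h_0$ is invariant under all $J_a$, and $h_a$ is invariant under $J_a$ and anti-invariant under the other two. Then $h_0(\cdot,J_2\cdot)$ is a harmonic form of type $(2,0)+(0,2)$ for $J_1$, with rate in $[-n,0)$. It vanishes by Lemma \ref{vanish}. So $h_a$ is the $J_a$-Hermitian part, and we conclude by applying Proposition \ref{types} and Lemma \ref{hermitian} to each $J_a$.
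\end{proof}

\begin{lemma}\label{gap}
If a nonzero $2$-form on $M$ has weight $k$ and Hodge eigenvalue $\kappa\in(0,4n-4)$, then $k=\pm1$ and $\kappa=2n-3$.
\end{lemma}

\begin{proof}
After conjugation we may assume $k\geq0$. Write $\kappa=s(s+2n-4)$ with $0<s<2$, and let $\alpha$ be the given form multiplied by $r^s$. By (\ref{forms}), $\alpha$ is harmonic of rate $s-2$. By Lemma \ref{hermitian}, it is of type $(1,1)$ for every $J_a$ and is annihilated by $X,\xi_1,\xi_2,\xi_3$.

Let $z_b$ be a local unitary frame of $\Theta$ with dual coframe $\zeta^b$. The parallel map $J_2$ takes $\Lambda^{0,1}$ isometrically onto $\Lambda^{1,0}$. Let $\varepsilon_1^b$ and $\varepsilon_2^b$ be exterior multiplication by $\bar\zeta^b$ and by $J_2\bar\zeta^b$, and let $\iota_1^b$, $\iota_2^b$ be their adjoints. For $i,j\in\{1,2\}$ put
$$
D_i=\sum_b\varepsilon_i^b\,\nabla_{\bar z_b},\qquad \iota_j=\sum_b\bar\zeta^b(\bar Z)\,\iota_j^b,\qquad A_{ij}=\sum_b\varepsilon_i^b\,\iota_j^b .
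$$
Thus $D_1=\db$ and $\iota_1$ is contraction with $\bar Z$, while $D_2$ and $\iota_2$ are their conjugates under $J_2$. We have
\begin{equation}\label{algebra}
D_iD_j^*+D_j^*D_i=\tfrac12\delta_{ij}\,\Delta,\qquad D_i\iota_j+\iota_jD_i=\delta_{ij}\nabla_{\bar Z}+A_{ij}.
\end{equation}
The first relation is the hyperk\"ahler Hodge identity \cite{Ve96}. The second follows from $\nabla_{\bar z_b}\bar Z=\bar z_b$.

On $\Lambda^{p,q}$ we have $A_{11}=q$ and $A_{22}=p$. The operator $A_{12}$ is a linear combination of the derivations induced by $J_2$ and $J_3$, so $A_{12}\alpha=0$. Also $\iota_j\alpha=0$. Finally $D_j^*\alpha=0$, since this is a harmonic $1$-form of rate $s-3\in(-2n,0)$.

Put $\ell=\frac12(s-k)$ and $\beta=D_1\alpha$. The form $\beta$ is harmonic of type $(1,2)$, rate $s-3$ and charge $k+1$. So $\nabla_{\bar Z}\alpha=(\ell-1)\alpha$ and $\nabla_{\bar Z}\beta=(\ell-2)\beta$. From (\ref{algebra}) we obtain successively
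$$
\iota_1\beta=\ell\alpha,\qquad\iota_2\beta=0,\qquad\iota_2D_2\beta=(\ell-1)\beta,\qquad D_1^*\beta=D_2^*\beta=0,\qquad D_2^*D_2\beta=0 .
$$
For $D=D_j$, the operator $\sigma(dr)^*$ in (\ref{green}) is $\iota_j$. Hence
$$
\|\beta\|^2=2(s+n-2)\,\ell\,\|\alpha\|^2,\qquad\|D_2\beta\|^2=2(s+n-3)(\ell-1)\,\|\beta\|^2 .
$$
Now $s+n-3>0$ and $\ell<1$. The second identity forces $\beta=0$, and the first then gives $s=k$. As $k$ is an integer and $0<s<2$, we get $s=k=1$.
\end{proof}

The two lemmas prove Theorem \ref{three}.

\begin{proof}[Proof of Corollary \ref{G2}]
If $\omega_1,\omega_2,\omega_3$ are the K\"ahler forms on the cone of a $3$-Sasakian $7$-manifold, then $\Psi=\frac12(\omega_1^2+\omega_2^2-\omega_3^2)$ is a parallel Cayley form. So $X\ip\Psi$ restricts to a nearly parallel ${\rm G}_2$ structure inducing $g$, see \cite{Ba93}.

Grove, Wilking and Ziller \cite[Theorems B and C]{GWZ08} showed that the principal $\SO(3)$ orbifold bundles $H_{2j-1}$ over Hitchin's self-dual Einstein orbifolds are smooth $3$-Sasakian $7$-manifolds. Their double covers are $2$-connected with $\pi_3=\Z_j$. Thus $b_2(H_{2j-1})=0$, and these manifolds are linearly stable by Theorem \ref{three}. For $j\geq2$ they do not have constant curvature.

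Next consider the $3$-Sasakian Aloff-Wallach space $N_{1,1}$. It is a simply connected principal $\SO(3)$-bundle over $\C P^2$ with $b_2=1$. Let $\alpha$ span its harmonic $2$-forms; it is invariant under the connected group $\SO(3)$. By the two lemmas, the negative eigenspace of $\Delta_E$ is spanned by the three tensors $\alpha(\cdot,J_a\cdot)$. The group $\Gamma\cong\Z_2\times\Z_2$ of diagonal matrices in $\SO(3)$ acts freely on $N_{1,1}$, and it acts on $J_1,J_2,J_3$ by its three non-trivial characters. So it preserves $\Psi$ and $\alpha$, but fixes no nonzero vector in the negative eigenspace. Hence $N_{1,1}/\Gamma$ is a linearly stable nearly parallel ${\rm G}_2$ manifold with $b_2=1$.
\end{proof}

\section{\bf Circle bundles over Hermitian symmetric spaces}

To reach the dimensions $\equiv1$ mod $4$, let $B=G/K$ be an irreducible compact Hermitian symmetric space of complex dimension $n$ and Fano index $I$. Let $M\to B$ be the simply connected Sasaki Einstein circle bundle, so that $B$ has Einstein constant $2(n+1)$. Put $u=(n+1)/I$. All weights on $M$ have the form $k=lu$ with $l\in\Z$, and horizontal tensors of this weight are tensors on $B$ twisted by $\Oo(l)$. Below, $TB$ is the holomorphic tangent bundle. We write $\Cas(\gamma)=\langle\gamma,\gamma+2\rho\rangle$, normalized to be $4(n+1)$ on the adjoint representation.

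\begin{lemma}\label{casimir}
Let $\nu\leq0$, and let $V_\gamma$ be an irreducible $G$-module of highest weight $\gamma$ consisting of tensors of weight $k$. Then
\begin{align*}
V_\gamma\subset\E^{1,1}_\nu&\quad\mbox{implies}\quad\nu=\Cas(\gamma)-4(n-1)-\tfrac{n-1}{n+1}k^2\quad\mbox{and}\quad|k|\leq2,\\
V_\gamma\subset\E^{0,2}_\nu&\quad\mbox{implies}\quad\nu=\Cas(\gamma)-4(n+1)-4k-\tfrac{n-1}{n+1}k^2\quad\mbox{and}\quad k\leq0 .
\end{align*}
\end{lemma}

\begin{proof}
View the harmonic extension $\phi$ of an element of $V_\gamma$ as a $(0,1)$-form with values in $\Theta^*$, respectively $\Theta$. Put $\lambda_0=k-2$, respectively $\lambda_0=k$. Then $\db^*\phi=0$ and, as in (\ref{cartan}), $\bar Z\ip\db\phi=\frac12(\lambda-\lambda_0)\phi$. By (\ref{green}),
$$
\|\db\phi\|^2=(\lambda+n)(\lambda-\lambda_0)\|\phi\|^2 .
$$
On $B$, $\phi$ defines a $\db_B^*$-closed $(0,1)$-form with values in $T^*B\otimes\Oo(l)$, respectively $TB\otimes\Oo(l)$. Along $M$ we have the orthogonal decomposition
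$$
\db\phi=\db_B\phi+\tfrac12(\lambda-\lambda_0)\,\db\log r^2\wedge\phi .
$$
In the second case we use that the $Z$-component of $\db\phi$ is a multiple of the skew part of $\phi$, which is zero. Since $|\db\log r^2|^2=2$ along $M$, it follows that
$$
2\|\db_B\phi\|^2=\big(\nu-\lambda_0(\lambda_0+2n)\big)\|\phi\|^2 .
$$
So $\lambda_0\leq0$. This gives the bounds on $k$, using conjugation in the first case.

By Kostant's formula \cite{Ko61}, twice the Dolbeault Laplacian of an irreducible homogeneous bundle of highest weight $w$ acts on $V_\gamma$ by $\Cas(\gamma)-\Cas(w)$. Hence
\begin{equation}\label{kostant}
2\|\db_B\phi\|^2=\big(\Cas(\gamma)-\Cas(w)\big)\|\phi\|^2 .
\end{equation}
Let $(n+1)\varpi$ be the sum of the non-compact positive roots $\beta$. In our normalization $\langle\beta,\varpi\rangle=2$, $\langle\varpi,\varpi\rangle=\frac{2n}{n+1}$ and $\langle\varpi,\rho\rangle=n$. In the first case $w=k\varpi-\beta$ with $\beta$ simple, so $\Cas(w)=(2n-4)k+\frac{2n}{n+1}k^2$. In the second case $w=k\varpi+\beta$ with $\beta$ the highest root, so $\Cas(w)=4(n+1)+(2n+4)k+\frac{2n}{n+1}k^2$. Comparing the two expressions for $\|\db_B\phi\|^2$ gives the result.
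\end{proof}

By Frobenius reciprocity, $V_\gamma$ contains an irreducible $K$-summand of the fibre of $\Lambda^{1,1}_0\otimes\Oo(l)$, respectively ${\rm Sym}^2TB\otimes\Oo(l)$, where $\Lambda^{1,1}_0$ denotes the primitive forms. We shall also use that $\Cas(\gamma)\geq\Cas(\gamma')$ for every dominant weight $\gamma'$ of $V_\gamma$.

\begin{prop}\label{homog}
The following Sasaki Einstein manifolds are strictly stable:
\begin{enumerate}
\item[(i)] the circle bundle $M_m=\SU(m)/(\SU(2)\times\SU(m-2))$ over the Grassmannian of $2$-planes in $\C^m$, for $m\geq7$;
\item[(ii)] the quotient of $M_m$ by the subgroup $\Z_m$ of the circle, for $m\geq4$;
\item[(iii)] the circle bundle $\Sp(3)/\SU(3)$ over $\Sp(3)/\U(3)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{types}, it suffices to show that neither case of Lemma \ref{casimir} occurs. In the first case we may assume $k\geq0$.

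For the Grassmannian we have $n=2m-4$ and $u=2-3/m>1$. The bundle $\Oo(1)$ has weight $e_1+e_2$, and $TB$ has the weights $e_i-e_j$ with $i\leq2<j$. Moreover $\Cas=2uF$, where
$$
F(\gamma)=\sum\gamma_i^2-\tfrac1m\Big(\sum\gamma_i\Big)^2+\sum(m+1-2i)\gamma_i .
$$
The minuscule weights $e_1+e_2$ and $-e_{m-1}-e_m$ have $F=2m-2-4/m$. Any other dominant weight congruent to one of them modulo the root lattice has $F\geq2m+2-4/m$. Indeed, $|\gamma|^2$ and $\langle\gamma,2\rho\rangle$, in the standard inner product, each increase by at least $2$.

In the first case $k=lu$ with $l\in\{0,1\}$, and
$$
\frac{\nu}{2u}=F(\gamma)-2m+\frac4u-\Big(1-\frac5{2m}\Big)l^2 .
$$
There is no invariant primitive $(1,1)$-form on $B$. So for $l=0$ we have $\gamma\neq0$, hence $F(\gamma)\geq2m$ and $\nu>0$. For $l=1$, the only $K$-summand of $\Lambda^2\C^m$ with the right central character is $\Oo(1)$, which does not occur in $\Lambda^{1,1}_0\otimes\Oo(1)$. So $F(\gamma)\geq2m+2-4/m$, and again $\nu>0$.

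In the second case write $k=-lu$ with $l\geq0$. Then
$$
\frac{\nu}{2u}=F(\gamma)-2m+2l-\Big(1-\frac5{2m}\Big)l^2 .
$$
Both irreducible summands of ${\rm Sym}^2TB\otimes\Oo(-l)$ contain the weight $(1-l,1-l,0,\dots,0,-1,-1)$, so $V_\gamma$ does too. For $l=0$ this gives $F(\gamma)\geq4m-4$ and $\nu>0$.

For $l=1$ and $\gamma\neq-e_{m-1}-e_m$ we get $\nu/2u\geq3-\frac3{2m}>0$. Suppose that $l=1$ and $\gamma=-e_{m-1}-e_m$. The central character of $\Lambda^{0,2}\otimes TB\otimes\Oo(-1)$ does not occur in $V_\gamma$, so $\db_B\phi=0$. By (\ref{kostant}), $F(\gamma)=F(-e_2-e_m)=4-4/m$. This is false for $m\geq4$.

For $l\geq2$, the dominant weight $(0,\dots,0,-1,-1,1-l,1-l)$ gives
$$
\frac{\nu}{2u}\;\geq\;\Big(1-\frac3{2m}\Big)l^2+(2m-6)\,l-2m-4 .
$$
The right side increases with $l$. At $l=2$ it equals $2m-12-6/m$, which is positive for $m\geq7$. This proves (i). At $l=m$ it equals $3m^2-\frac{19}2m-4$, which is positive for $m\geq4$. Tensors on $M_m/\Z_m$ only involve $l\in m\Z$, so (ii) follows.

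For $\Sp(3)/\U(3)$ we have $n=6$ and $u=7/4$. The bundle $\Oo(1)$ has weight $(1,1,1)$, and $TB$ has the weights $e_i+e_j$. Here $\Cas=uF$ with $F(\gamma)=\sum\gamma_i(\gamma_i+8-2i)$.

In the first case $l\in\{0,1\}$ and $\nu/u=F(\gamma)-\frac{80}7-\frac54l^2$. For $l=0$, $\gamma$ is a nonzero element of the root lattice, so $F(\gamma)\geq F(1,1,0)=12$. For $l=1$, $V_\gamma$ has a weight with coordinate sum $3$, so $F(\gamma)\geq F(1,1,1)=15$. Both give $\nu>0$.

In the second case $k=-lu$ and $\nu/u=F(\gamma)-16+4l-\frac54l^2$. Both summands of ${\rm Sym}^2TB\otimes\Oo(-l)$ contain the weight $(2-l,2-l,-l)$. So $F(\gamma)$ is at least $28$, $15$ and $3l^2+4l-4$ for $l=0$, $l=1$ and $l\geq2$ respectively. Then $\nu/u$ is at least $12$, $\frac74$ and $\frac74l^2+8l-20\geq3$. This proves (iii).
\end{proof}

The manifolds $M_m$ are unstable for Perelman's $\nu$-entropy in conformal directions \cite{WW18}. So, unlike the metrics of Theorem \ref{sphere}, they are not dynamically stable.

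\begin{proof}[Proof of Theorem \ref{all}]
Dimension $5$ is covered by Theorem \ref{sphere}, and dimension $7$ by the manifolds $H_{2j-1}$, $j\geq2$. In dimension $11$ take the $3$-Sasakian space ${\rm G}_2/\Sp(1)$, and in dimension $4p+3$ with $p\geq3$ take $\SO(p+4)/(\SO(p)\times\Sp(1))$. These are simply connected and of type $\SO(3)$ \cite[Ch.~13]{BG08}. They have $b_2=0$ because the isotropy groups are semisimple. So they are linearly stable by Theorem \ref{three}.

Proposition \ref{homog} gives simply connected examples in dimension $13$ and in all dimensions $4m-7\geq21$. It also gives $M_4/\Z_4$ and $M_6/\Z_6$, of dimensions $9$ and $17$. None of the homogeneous examples has constant curvature, since their bases are not projective spaces.

In every case the cone has a parallel holomorphic volume form. For $M_m/\Z_m$ this holds because $\Omega$ has weight $n+1=mu$. So the holonomy of the cone lies in $\SU(n+1)$, and the manifold carries real Killing spinors \cite{Ba93}.
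\end{proof}

\end{document}
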